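\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Obstacle problems for integro-differential operators: failure of generic regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that free boundaries in obstacle problems for stable operators need not be generically smooth. For every order $2s<1/3$ and every large dimension, we construct symmetric stable operators with positive, real analytic kernels, and an open set of obstacles for which the free boundary always contains a Cantor set of degenerate points. Thus the analogue of Schaeffer's conjecture is false in the class of operators for which Abatangelo and Ros-Oton proved smoothness near regular points.

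The proof rests on a solution that contains many small copies of itself, and keeps containing some of them when the data are perturbed.
\end{abstract}

\maketitle

\section{Introduction}

The value function of an optimal stopping problem for a symmetric stable process solves
\begin{equation}\label{obstacle}
\min\{Lu,\,u-\varphi\}=0\quad\text{in }\R^n,\qquad \lim_{|x|\to\infty}u(x)=0,
\end{equation}
where the obstacle $\varphi$ is the payoff and
\begin{equation}\label{L}
Lu(x)=L_Ku(x)=\mathrm{p.v.}\int_{\R^n}\big(u(x)-u(x+y)\big)K(y)\,dy.
\end{equation}
We work under the most favourable assumptions on the kernel:
\begin{equation}\label{K}
K\text{ is even, homogeneous of degree }-n-2s,\text{ and positive and }C^\infty\text{ on }\Sn.
\end{equation}
All obstacles are such that $\{\varphi>0\}$ is bounded.

Caffarelli, Ros-Oton, and Serra \cite{CRS}, extending the theory for $(-\Delta)^s$ in \cite{Sil,CSS}, divided the free boundary $\partial\{u>\varphi\}$ into \emph{regular} points, where $u-\varphi$ grows like $r^{1+s}$, and \emph{degenerate} points, where it vanishes faster. Abatangelo and Ros-Oton \cite{AR} then proved that, for smooth obstacles, the free boundary is $C^\infty$ near every regular point. Degenerate points are therefore the only obstruction to smoothness. They do occur, and for special smooth obstacles they form very wild sets \cite{FR}. The natural hope is that they disappear when the obstacle is perturbed.

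For the Laplacian this is Schaeffer's conjecture \cite{Sch}. It was proved in the plane by Monneau \cite{Mon} and for $n\le4$ by Figalli, Ros-Oton, and Serra \cite{FRS}; the recent preprints \cite{Kim,Hu} treat $n=5,6$. For the fractional Laplacian, Fern\'andez-Real and Ros-Oton \cite{FR} showed that the degenerate set generically has dimension at most $n-2$. It is generically empty for $n\le3$, by Fern\'andez-Real and Torres-Latorre \cite{FT} for $s=\frac12$ and by Carducci and Colombo \cite{CC} for all $s$. These nonlocal results use the extension problem and its monotonicity formulas. To our knowledge, the question was open for the class \eqref{L}--\eqref{K}.

In this paper we show that, for this class, the answer is negative.

\begin{theorem}\label{thm:main}
Let $s\in(0,\frac16)$. There are $n_0$ and $c>0$, depending only on $s$, with the following property. For every $n\ge n_0$ there is a nonempty set $\mathcal K$ of kernels, $C^{13}(\Sn)$-open in the class \eqref{K}, such that for each $K\in\mathcal K$ one can find $\varphi_0\in C_c^\infty(\R^n)$ and $\eps_0>0$ for which the following holds.

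If $\|\varphi-\varphi_0\|_{C^{14}(\R^n)}<\eps_0$ and $u$ solves \eqref{obstacle}, then $\partial\{u>\varphi\}$ contains a Cantor set $\Sigma$ with
\[
\dim_{\mathcal H}\Sigma\ge\frac{c\,n}{\log n}.
\]
Every $x_0\in\Sigma$ is a degenerate point of finite order: for some constant $C_*$,
\begin{equation}\label{order}
C_*^{-1}\rho^{13}\le\sup_{B_\rho(x_0)}(u-\varphi)\le C_*\rho^{11}\qquad\text{for }0<\rho<1.
\end{equation}
Moreover, every neighbourhood of $x_0$ contains infinitely many components of $\{u>\varphi\}$, and the free boundary is not locally connected at $x_0$.
\end{theorem}

Since the set of obstacles is open, generic regularity fails both in the sense of Baire category and in the sense of measure. It is not restored by analyticity, nor by passing to the monotone families used in \cite{FRS,FR,FT,CC}.

\begin{corollary}\label{cor:analytic}
Let $s$ and $n$ be as above. There are a kernel as in \eqref{K} that coincides with a polynomial on $\Sn$, a real analytic obstacle $\varphi$, and $t_0>0$, such that the conclusion of Theorem \ref{thm:main} holds for $\varphi-t$ for \emph{every} $t\in(-t_0,t_0)$.
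\end{corollary}

Our kernels are within relative distance $1/n$, in $L^1(\Sn)$, of the kernel of $(-\Delta)^s$. The theorem says nothing about $(-\Delta)^s$ itself, or about the Laplacian. The dimension $n_0$ given by the proof is very large, and we do not know whether the restriction on $s$ can be removed.

\subsection{Strategy of the proof}

The function $w=u-\varphi$ solves $\min\{Lw-f,w\}=0$ with \emph{source} $f=-L\varphi$. If $w$ vanishes on an annulus, its inner part solves the same problem with the effective source $F=f+K*w_{\rm out}$, where $w_{\rm out}$ is the outer part. We construct a polynomial $f$ and a kernel $K$ such that, near a point $x_*$, the function $F$ contains $2^n$ copies of $f$, of height $\eps^{12}$ and width less than $\eps$. By scale invariance each copy produces copies of its own, and a nested sequence of copies shrinks to a degenerate point.

The difficulty is that errors are magnified by $\eps^{-12}$ in each generation. We control them in three steps.
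\begin{itemize}
\item[(a)] After zooming in, the error in a copy is a polynomial of degree $12$, up to a much smaller remainder.
\item[(b)] The kernel is chosen so that, modulo the symmetries of the problem, the first order effect of \emph{any} such polynomial on $F$ is constant near $x_*$, to very high order.
\item[(c)] This constant is not cancelled. Instead, the $2^n$ copies sit at slightly different levels, and we follow those whose level compensates it.
\end{itemize}
Step (c) needs more than $\eps^{-14}$ copies. Every loss in the construction is a power of $n$, so we can take $\eps=n^{-N}$, and $2^n$ copies suffice when $n$ is large. The mechanism in (c) is borrowed from the blenders of Bonatti and D\'iaz \cite{BD}, and is related to Whitney's example \cite{Whi} of critical values that fill an interval.

\subsection{On the cancellation in step (b)}

A nondegenerate maximum of the source, of height $r^2$, creates an almost ellipsoidal component of $\{w>0\}$ of radius $r$. The derivative of $w$ with respect to that height behaves like the $s$-th power of the distance to the free boundary. Suppose that a part of $K$ is concentrated on the lines through $x_*$ that graze the component at relative depth $\delta$. Then a unit change of height changes $\nabla F(x_*)$ by about $r^{2s}\delta^{s-1/2}$ times the mass of this part. We know the shape of the component with relative precision $r$, so we may take $\delta$ slightly larger than $r$. The gain is then large if $s<\frac16$.

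Small components can thus act as amplifiers. It remains to place enough of them, in such a way that their heights determine the perturbation up to symmetries. This is done by a tomography argument and a random choice.

\subsection{Organization of the paper}

Section \ref{sec:wells} deals with almost quadratic sources and with kernels supported in thin cones. In Section \ref{sec:detect} we define the source and place the amplifiers. Step (b) is carried out in Section \ref{sec:cancel}, and steps (a) and (c) in Section \ref{sec:replicate}. Theorem \ref{thm:main} and Corollary \ref{cor:analytic} are proved in Section \ref{sec:final}. Two elementary lemmas are left to an appendix.

\subsection{Notations}

We fix $s\in(0,\frac16)$ and the even integer $p=22000$, and write $x=(x',x_n)$. A \emph{kernel} is an even function, homogeneous of degree $-n-2s$ and continuous on $\Sn$. Its \emph{mass} is $\|K\|=\int_{\Sn}|K|$, and $K_0=|\Sn|^{-1}|y|^{-n-2s}$ has mass one. Off the support of $u$ we have $-L_Ku=K*u$.

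The space of polynomials of degree at most $k$ is $\PP_k$, and $|Q|$ is the Euclidean norm of the coefficients of $Q$. Matrices carry the operator norm. We set $\|u\|_{(\rho)}=|B_\rho|^{-1}\int_{\R^n}|u|$.

Constants $C,c>0$ never depend on $n$. We write
\[
a\lesssim b\quad\text{or}\quad a=\OO(b)\qquad\text{to mean}\qquad |a|\le n^{C}b.
\]
Besides $r_0=n^{-3}$ we use four small parameters,
\[
r_1=n^{-N_1},\qquad m=n^{-N_2},\qquad r=n^{-N_3},\qquad \eps=n^{-N_4}.
\]
The exponents are chosen in this order, each large in terms of $s$ and of the previous ones, and $n$ is taken large at the very end. In an estimate that is used to choose $N_i$, the hidden exponent $C$ depends only on $s$ and $N_1,\dots,N_{i-1}$. By Lemma \ref{lem:poly}, the norms we use on $\PP_k$ are equivalent in the sense of $\lesssim$.

\section{Almost quadratic sources and thin kernels}\label{sec:wells}

Here we describe a single small component of $\{w>0\}$ and its effect far away. We call $K$ \emph{admissible} if $K\ge K_0/2$ and $\|K-K_0\|\le1/n$. All obstacle problems below are for admissible kernels.

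\subsection{Basic facts}

Since $2s<1$, for every kernel $K$ and every bounded Lipschitz $u$ the function $L_Ku$ is continuous, and
\begin{equation}\label{interp}
\|L_Ku\|_\infty\le C\|K\|\,\|u\|_\infty^{1-2s}\|\nabla u\|_\infty^{2s}.
\end{equation}
Also $L_K=\int_{\Sn}L_\omega K(\omega)\,d\omega$, where $L_\omega$ is a fixed multiple of the one-dimensional fractional Laplacian in direction $\omega$. We recall from \cite{Dyda} that, in $(-1,1)$, the function $(-\Delta)^s(1-t^2)_+^s$ is a positive constant and $(-\Delta)^s(1-t^2)_+^{1+s}$ is a positive multiple of $1-(1+2s)t^2$. In particular, $L_K(R^2-|x|^2)^s_+=c\|K\|$ in $B_R$ when $K\ge0$.

Let $U$ be a ball of radius $R$. A \emph{solution in $U$ with source $f$} is a Lipschitz function $w\ge0$, compactly supported in $U$, such that $\min\{Lw-f,w\}=0$ in $U$. For a bounded open set $\Omega$, let $G_\Omega h\in H^s_0(\Omega)$ be the weak solution of $LG_\Omega h=h$ in $\Omega$. We use the following standard facts.
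\begin{itemize}
\item[(F1)] If $\bar w\ge0$ is bounded and Lipschitz, and $L\bar w\ge f$ in $\{w>0\}$, then $w\le\bar w$.
\item[(F2)] If $f$ is Lipschitz, and $L\bar w\ge f$ in $U$ for a Lipschitz $\bar w\ge0$ compactly supported in $U$, then a solution exists.
\item[(F3)] Solutions satisfy $\|w_1-w_2\|_\infty\le CR^{2s}\|f_1-f_2\|_\infty$ and $\|\nabla w\|_\infty\le CR^{2s}\|\nabla f\|_\infty$.
\item[(F4)] If $\Omega\subset\Omega'$ and $h\ge0$, then $0\le G_\Omega h\le G_{\Omega'}h$. For open $\Omega\subset U$ we have $w\ge G_\Omega f$, with equality for $\Omega=\{w>0\}$.
\end{itemize}
Indeed, (F1) and (F4) are the maximum principle. For (F3), compare with a multiple of $(R^2-|x|^2)_+^s$, and apply this also to small translates of $w$. For (F2), take the variational solution. It lies below $\bar w$, and the same comparison with its translates shows that it is Lipschitz.

We often rescale without comment: $a\rho^{2s}w((x-y)/\rho)$ is a solution with source $af((x-y)/\rho)$.

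\subsection{Ellipsoids and their perturbations}

For the fractional Laplacian, the ellipsoidal solutions in the next lemma were found by Kitano \cite{Kit}, using formulas from \cite{AJS}.

\begin{lemma}\label{lem:ellipsoid}
Let $K$ be admissible and let $H$ be symmetric with $|H-I|\le2/n$. There are $c_0\in[1/C,C]$ and a symmetric matrix $M$ with $|M-I|\le C/n$, both continuous in $(K,H)$, such that for $t>-1$ the function $W_t=c_0(1+t-x\cdot Mx)_+^{1+s}$ satisfies
\[
\min\{LW_t-(1+t-x\cdot Hx),\,W_t\}=0\quad\text{and}\quad LW_t\ge-2s(1+t)\qquad\text{in }\R^n.
\]
If $K=K_0$ and $H=(1+2s/n)I$, then $M=I$.
\end{lemma}

\begin{proof}
By scaling we take $t=0$. Let $W=(1-x\cdot Mx)_+^{1+s}$ and $\mu=\omega\cdot M\omega$. The one-dimensional formula gives, with $a=a(s)>0$,
\begin{equation}\label{line}
L_\omega W(x)=a\mu^s\big(1-x\cdot Mx-2s\,\mu^{-1}(x\cdot M\omega)^2\big)\qquad\text{in }\{W>0\}.
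\end{equation}
As we move away from the ellipsoid along a line of direction $\omega$ that meets it, the left-hand side increases and the right-hand side decreases. On lines that miss it, the left-hand side is zero and the right-hand side is nonpositive. So \eqref{line} holds with ``$\ge$'' in all of $\R^n$, and $L_\omega W\ge-2sa\mu^s$.

It now suffices to take $c_0=(a\int\mu^sK)^{-1}$ and to solve
\[
H=M+2s\,M\,\frac{\int_{\Sn}\omega\otimes\omega\,\mu^{s-1}K}{\int_{\Sn}\mu^sK}\,M .
\]
We have $\int_{\Sn}(e\cdot\omega)^2K\le2/n$ for $|e|=1$. Hence the last term and its differential in $M$ are bounded by $C/n$ on $\{|M-I|\le\frac12\}$, and the contraction principle applies.
\end{proof}

\begin{lemma}\label{lem:well}
Let $K,H$ be as above, and assume $\|f-(1-x\cdot Hx)\|_{C^1(B_2)}\le t\le n^{-2}$. Then the solution $w=w[f]$ in $B_2$ exists. With $\Omega=\{w>0\}$, the following hold.
\begin{itemize}
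\item[(a)] $W_{-t}\le w\le W_t$, and $\dot W_{-t}\le G_\Omega1\le\dot W_t$, where $\dot W_t=\partial_tW_t$. Also $Lw\ge-\frac12$ outside $B_2$.
\item[(b)] If $\|\ell\|_{C^1(B_2)}\le n^{-2}$, then $\|w[f+\ell]-w-G_\Omega\ell\|_{(1)}\lesssim\|\ell\|_\infty^2$.
\item[(c)] Let $(\tilde K,\tilde f)$ be another such pair, and $\Delta=\|K-\tilde K\|+\|f-\tilde f\|_\infty$. Then $\|w-\tilde w\|_\infty\le C\Delta$ and $\|G_\Omega\ell-\tilde G_{\tilde\Omega}\ell\|_{(1)}\lesssim\Delta^{1/2}\|\ell\|_{C^1(B_2)}$.
\item[(d)] If $f$ is a polynomial, then $G_\Omega f=w$, $G_\Omega\partial_if=\partial_iw$, and $G_\Omega(x\cdot\nabla f)=x\cdot\nabla w-2sw$.
\end{itemize}
\end{lemma}

\begin{proof}
Existence and the bounds on $w$ follow from (F1), (F2), and Lemma \ref{lem:ellipsoid}; the same applies to $f+\ell$. Outside $B_2$ we have $Lw\ge LW_t\ge-\frac12$. All supports lie in $B_{1+C/n}$, whose volume is at most $C|B_1|$.

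For (b), let $\Omega'=\{w[f+\ell]>0\}$. By (F4),
\[
G_\Omega\ell\le w[f+\ell]-w\le G_{\Omega'}\ell .
\]
The solution with source $f_\lambda=\lambda^2f(\cdot/\lambda)$ has positivity set $\lambda\Omega$. Since $2f-x\cdot\nabla f\ge1$, we have $f_{\lambda_-}\le f+\ell\le f_{\lambda_+}$ in $B_{3/2}$ for $\lambda_\pm=1\pm2\|\ell\|_\infty$. So both $\Omega$ and $\Omega'$ lie between $\lambda_-\Omega$ and $\lambda_+\Omega$. By (F4) and scaling,
\begin{equation}\label{sandwich}
\int|G_{\Omega'}\ell-G_\Omega\ell|\le2\|\ell\|_\infty\int(G_{\lambda_+\Omega}1-G_{\lambda_-\Omega}1)=2\|\ell\|_\infty\big(\lambda_+^{n+2s}-\lambda_-^{n+2s}\big)\int G_\Omega1 ,
\end{equation}
and (b) follows.

Applied to quadratic sources, (b) gives $G_{\{W_t>0\}}1=\dot W_t$, which completes (a). Applied to translates and dilates of $f$, it gives (d).

For (c), note that $\tilde w$ is a solution for $L_K$ with source $\tilde f+(L_K-L_{\tilde K})\tilde w$. The first bound follows from (F3) and \eqref{interp}. For the second, let $\|\ell\|_{C^1}=1$, and use (b) to compare both terms with difference quotients of step $n^{-2}\Delta^{1/2}$.
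\end{proof}

\subsection{Channels}

Let $1\le|y-z|\le n$ and $0<\rho\le r_0$. Let $T$ be a matrix with $|T^{\mathsf T}T-I|\le C/n$ and $y-z=\dd\,Te_n$ for some $\dd>0$. Given a \emph{profile} $\kappa\in C_c^\infty(\R^{n-1})$ supported in $\{|\zeta|<2\}$, the \emph{channel from $y$ to $z$ of radius $\rho$} is the kernel $A$ defined by
\[
A(T\xi)=\frac1{|TB_\rho|}\,\Big|\frac{\xi_n}{\dd}\Big|^{-n-2s}\kappa\Big(\frac{\dd\,\xi'}{\rho\,\xi_n}\Big).
\]
It is smooth on $\Sn$, and it is supported within an angle $C\rho$ of the line $\R(y-z)$. Integration over $\{|\xi_n|>\frac12\}$ and direct differentiation give, for each fixed $j$,
\begin{equation}\label{mass}
\|A\|\lesssim\frac{\|\kappa\|_{L^1}}{\rho\,|B_1|},\qquad |D^jA(x)|\lesssim\frac{(Cn)^n}{|B_\rho|}\,\rho^{-j}\|\kappa\|_{C^j}\,|x|^{-n-2s-j}.
\end{equation}

Let $u(y+\rho T\eta)=U(\eta)$, with $U$ supported in $B_3$, and let $x=z+\rho T\xi\in B_{r_0}(z)$. Set $t=1+\rho(\eta_n-\xi_n)/\dd$, so that $|t-1|\le Cn^{-3}$. Then
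\begin{equation}\label{xray}
\begin{split}
A*u(x)&=\frac1{|B_1|}\int U(\eta)\,t^{-n-2s}\,\kappa\Big(\frac{\eta'-\xi'}t\Big)\,d\eta\\
&=\frac1{|B_1|}\int\kappa(\zeta)\int t^{-1-2s}\,U(\xi'+t\zeta,\eta_n)\,d\eta_n\,d\zeta .
\end{split}
\end{equation}
In particular,
\begin{equation}\label{smoothing}
\|A*u\|_{C^j(B_{r_0}(z))}\lesssim\rho^{-j}\|\kappa\|_{C^j}\|u\|_{(\rho)} .
\end{equation}

\section{Detecting perturbations of the source}\label{sec:detect}

In this section we define the source, and we create a family of small maxima whose heights detect all relevant perturbations.

\subsection{The source}

Let $\chi(t)=\frac14(t+2)^2(t-1)^2(t+1)$, so that $\chi(0)=1$ and $\chi'(0)=0$. Consider the polynomial of degree $10$
\[
g(x)=-\frac14\Big(x_n^2(x_n+2)^2(x_n-1)^4+\sum_{i<n}\big(x_i^2-\chi(x_n)\big)^2+\frac94\,x_n^4(x_n-1)^2|x'|^2\Big).
\]
Its zeros, which we call \emph{sites}, are
\[
b=-2e_n,\qquad x_*=e_n,\qquad\text{and the points of}\quad Z=\{-1,1\}^{n-1}\times\{0\}.
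\]
Its Hessian is $-162I$ at $b$ and $-2I$ on $Z$, and $g$ vanishes to order four at $x_*$. Near the sites $|D^3g|\le Cn$, so $g$ is uniformly concave in the balls of radius $r_0$ about $b$ and about the points of $Z$.

At distance at least $r_0$ from the sites we have $g\le-n^{-C}$. Indeed, this comes from the first term if $\dist(x_n,\{-2,0,1\})\ge r_0^2/n^2$, and from one of the terms $(x_i^2-\chi)^2$ otherwise. Also $g\le Cn-4|x|^2$ in $\R^n$.

We set
\[
f_1=g+\frac{r_1^2\,x_n^4(x_n-1)^4}{16(1+2s/n)},\qquad f_2=f_1-m\,\chi(x_n)^2,\qquad f=f_2-q .
\]
The polynomial $q$ and the kernel will be found together, in the convex set
\[
\mathcal D=\big\{(K,q):\ K\ge K_0,\ \ \|K-K_0\|\le m^{1/2},\ \ q\in\PP_2,\ \ |q|\le m^2\big\}.
\]
We have $f_1\le g/2$ where $|x_n+2|\ge2r_1$, and $f_1\le g+Cr_1^2$ elsewhere. Hence, for an absolute constant $C_0\geq1$,
\begin{equation}\label{negative}
\begin{gathered}
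f\le-n^{-C_0}\ \text{ at distance}\ge r_0\text{ from the sites},\qquad f\le n^{C_0}-|x|^2\ \text{ in }\R^n,\\
f\le-m/2\ \text{ in }B_{r_0}(z)\text{ for }z\in Z,\qquad 0\le-f_2\lesssim|x-x_*|^4\ \text{ in }B_{r_0}(x_*).
\end{gathered}
\end{equation}
Moreover, with an error measured in $\PP_{10}$,
\begin{equation}\label{atb}
f_1(b+r_1\eta)=\frac{81r_1^2}{1+2s/n}\Big(1-(1+2s/n)|\eta|^2+\OO(r_1)\Big).
\end{equation}
So Lemma \ref{lem:well} applies in $B_{2r_1}(b)$. We denote by $w_\circ$ the solution there for $K_0$ and $f_1$, and by $w_b$ the solution for $K$ and $f$, where $(K,q)\in\mathcal D$. The Green operators of their positivity sets are $G_\circ$ and $G_b$.

The perturbations to be detected form the space
\[
V=\{\ell\in\PP_{12}:\ \ell(b)=0,\ \nabla\ell(b)=0,\ \Delta\ell(b)=0\}.
\]
It is a complement of the symmetries. Indeed, \eqref{atb} also holds for $f$. Matching value, gradient, and Laplacian at $b$, we can therefore write any $\ell_1\in\PP_{12}$ as
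\begin{equation}\label{split}
\ell_1=\ell+\alpha f+v\cdot\nabla f+\alpha'(x-b)\cdot\nabla f,\qquad \ell\in V,\qquad|\ell|+|\alpha|+|v|+|\alpha'|\lesssim r_1^{-2}|\ell_1|.
\end{equation}

\subsection{Probes}

Let $0\le\kappa_0\le1$ be a standard cutoff in $\R^{n-1}$, equal to $1$ for $|\zeta|\le1+1/n$ and to $0$ for $|\zeta|\ge1+2/n$. A \emph{probe at} $z\in Z$ is a channel $P$ from $b$ to $z$ of radius $r_1$, with $T$ a fixed orthogonal matrix depending on $z$, and with profile
\[
a_P\,\kappa_0(\zeta)\,(2+\zeta^\alpha),\qquad|\alpha|\le12 .
\]
The constant $a_P$ is determined by $P*w_\circ(z)=1$. By \eqref{xray}, $1\le a_P\lesssim r_1^{-3}$. Probes are nonnegative, and there are at most $n^{12}$ of them at each $z$.

Let $(K,q)\in\mathcal D$ and $0<r\le m$. At $z$ we have $f=-m+\OO(m^2)$, $\nabla f=\OO(m^2)$, and $D^2f=-2I+\OO(m)$. By Lemma \ref{lem:well}(c),
\begin{equation}\label{close}
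\|w_b-w_\circ\|_{(r_1)}\lesssim m^{1/2},\qquad\|G_b\ell-G_\circ\ell\|_{(r_1)}\lesssim m^{1/4}|\ell|\quad\text{for }\ell\in\PP_{12}.
\end{equation}
For $0\le t\le2m$, the function $f+tP*w_b$ is uniformly concave in $B_{r_0}(z)$ by \eqref{smoothing}, and its maximum increases strictly with $t$. So there is a unique $t_z$ for which this maximum equals $r^2$, and the maximum is attained at a unique point $\hat z$. Both depend continuously on $(K,q)$, and
\begin{equation}\label{tz}
t_z=m+\OO(m^{3/2}),\qquad\hat z=z+\tfrac m2\,P*\nabla w_\circ(z)+\OO(m^{3/2}).
\end{equation}
If $\ell$ is added to $f$, the first order change in the height of the maximum is
\[
\RR_z(\ell)=(\ell+t_zP*G_b\ell)(\hat z).
\]

The main result of the section is the following. Its hidden exponent does not depend on $N_2$.

\begin{proposition}\label{prop:detect}
There are a set $Z_*\subset Z$ of $n^{p+27}$ points, and a probe $P_z$ at each $z\in Z_*$, such that the following holds for all $(K,q)\in\mathcal D$ and $0<r\le m$. Every linear map $\Gamma:V\to\PP_{p-1}$ can be written as
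\[
\Gamma\ell=\sum_{z\in Z_*}\RR_z(\ell)\,\psi_z,\qquad\psi_z\in\PP_{p-1},\quad(\hat z-x_*)\cdot\nabla\psi_z=0,\quad|\psi_z|\lesssim m^{-1}|\Gamma| .
\]
Moreover, $\sum_{z\in Z_*}t_z\|P_z\|\le\frac12m^{1/2}$.
\end{proposition}

We first show that thirteen views of the component at $b$ determine $\ell$, even if each view is altered by a different symmetry. This lemma fixes $N_1$.

\begin{lemma}\label{lem:tomography}
Let $z_0,\dots,z_{12}\in Z$ satisfy $|z_i\cdot z_j|\le n^{3/4}$ for $i\ne j$. Then, for all $\ell\in V$, $\alpha_j\in\R$, and $v_j\in\R^n$,
\[
|\ell|\lesssim r_1^{-13}\,\max_j\ \max_{P\text{ probe at }z_j}\big|P*(G_\circ\ell+\alpha_jw_\circ+v_j\cdot\nabla w_\circ)(z_j)\big| .
\]
\end{lemma}

\begin{proof}
Let $y_j=(z_j-b)/|z_j-b|$; these vectors are almost orthonormal. Since $\operatorname{div}(yP(y))=-2sP(y)$,
\[
P*\big((z_j-b)\cdot\nabla w_\circ\big)(z_j)=P*\big((x-b)\cdot\nabla w_\circ-2sw_\circ\big)(z_j).
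\]
By Lemma \ref{lem:well}(d), we may thus replace $\alpha_jw_\circ+v_j\cdot\nabla w_\circ$ by $G_\circ\tilde Q_j$, where $\tilde Q_j$ is a combination of $f_1$, $(x-b)\cdot\nabla f_1$, and derivatives of $f_1$ orthogonal to $y_j$.

From now on we use the variable $\eta=(x-b)/r_1$, also for norms of polynomials. This costs at most the factor $r_1^{-12-2s}$. By \eqref{atb}, $\tilde Q_j=Q_j+\OO(r_1|Q_j|)$, with $Q_j$ in the span of $1$, $|\eta|^2$, and the functions $v\cdot\eta$, $v\perp y_j$.

Let $G_{B_1}$ be the Green operator for $K_0$, and set $\langle\psi,\ell\rangle=|B_1|^{-1}\int\psi\,G_{B_1}\ell$. This is an $O(n)$-invariant inner product on $\PP_{12}$. Its norm is equivalent to $|\cdot|$ in the sense of $\lesssim$. For the lower bound, test the equation for $G_{B_1}\ell$ with $\ell\,(1-|\eta|^2)_+$, and use Cauchy--Schwarz, \eqref{interp}, and Lemma \ref{lem:poly}.

The set $\{w_\circ>0\}$ lies between two balls of radii $1+\OO(r_1)$. As in \eqref{sandwich}, $\|G_\circ Q-G_{B_1}Q\|_{(1)}\lesssim r_1|Q|$ for $Q\in\PP_{12}$. Let $\beta$ be the maximum in the statement, in the new variables. By \eqref{xray} with $\xi=0$,
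\begin{equation}\label{views}
|\langle\psi,\ell+Q_j\rangle|\lesssim\big(\beta+r_1|\ell|+r_1|Q_j|\big)|\psi|\qquad\text{if }\psi\in\PP_{12},\ \ y_j\cdot\nabla\psi=0 .
\end{equation}

Let $\varsigma$ be $|\eta|^2$ minus the constant that makes it orthogonal to $1$. For unit vectors $e$ we have $\langle(e\cdot\eta)^2,\varsigma\rangle=\langle\varsigma,\varsigma\rangle/n$. Testing \eqref{views} with $1$, $e\cdot\eta$, and $(e\cdot\eta)^2$, for $e\perp y_j$, we get $|Q_j|\lesssim\beta+|\ell|$ if $N_1$ is large. So the bracket in \eqref{views} is $\lesssim\beta':=\beta+r_1|\ell|$.

Let $\ell^\perp$ be the component of $\ell$ orthogonal to $\spn\{1,\eta_1,\dots,\eta_n,\varsigma\}$, and write
\[
\ell+Q_j=\ell^\perp+a_j+v_j'\cdot\eta+c_j\varsigma .
\]
Testing with $1$ and $e\cdot\eta$ shows that $a_j$, and the part of $v'_j$ orthogonal to $y_j$, are $\lesssim\beta'$. By reflection, $y_j\cdot\eta$ is orthogonal to every $\psi$ in \eqref{views}. Hence $|\langle\psi,\ell^\perp+c_j\varsigma\rangle|\lesssim\beta'|\psi|$ for these $\psi$. Taking $\psi=(e\cdot\eta)^2$ with $e$ orthogonal to all the $y_j$ gives $|c_j-c_0|\lesssim\beta'$.

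Finally, every $\psi\in\PP_{12}$ is a sum $\sum_j\psi_j$ with $y_j\cdot\nabla\psi_j=0$ and $|\psi_j|\lesssim|\psi|$. To see this, complete the $y_j$ to an almost orthonormal basis; in the corresponding coordinates each monomial omits one of the first thirteen variables. Taking $\psi=\ell^\perp$ we obtain $|\ell^\perp|\lesssim\beta'$. Since $\ell\in V$, we have $|\ell|\lesssim|\ell^\perp|$. The term $r_1|\ell|$ is absorbed if $N_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:detect}]
Hidden exponents may now depend on $N_1$. If $\nu\perp\hat z-x_*$, then $\psi_\nu(X)=\sum_{j<p}(\nu\cdot X)^j$ is an allowed choice for $\psi_z$. A linear functional on the maps $V\to\PP_{p-1}$ takes the value $\RR_z(\Lambda(\nu))$ at $\ell\mapsto\RR_z(\ell)\psi_\nu$, where $\Lambda:\R^n\to V$ is a polynomial of degree less than $p$ and of equivalent norm. By duality, it is enough to achieve the following: for every such $\Lambda$ with $|\Lambda|=1$,
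\begin{equation}\label{dual}
|\RR_z(\Lambda(\nu))|\gtrsim m\qquad\text{for some }z\in Z_*\text{ and }\nu\perp\hat z-x_*\text{ with }|\nu|\lesssim1 .
\end{equation}

\emph{Step 1: expansion.} For $\nu'\in\R^{n-1}$ with $|\nu'|\le1$, the vector $\nu(x)=\big(\nu',\nu'\cdot x'/(1-x_n)\big)$ is orthogonal to $x-x_*$. Let $k(x)$ be the value at $x$ of the polynomial $\Lambda(\nu(x))$, and let $\ell=\Lambda(\nu(z))$. By \eqref{close}, \eqref{tz}, and $P*w_\circ(z)=1$,
\begin{equation}\label{I}
\RR_z\big(\Lambda(\nu(\hat z))\big)=\mathcal I+\OO(m^{5/4}),\qquad
\mathcal I:=m\,P*\Big(G_\circ\ell+\frac{k(z)}m\,w_\circ+\frac12\nabla k(z)\cdot\nabla w_\circ\Big)(z).
\end{equation}
The quantity $\mathcal I=\mathcal I(\Lambda,\nu',z,P)$ does not depend on $K,q,r$. It is linear in $\Lambda$, with norm $\lesssim1$. The function in parentheses does not depend on $P$.

\emph{Step 2: a fixed $\Lambda$.} Choose a set $J\subset\{1,\dots,n-1\}$ of $p$ indices such that the largest coefficient of $\Lambda$ involves only $\nu_n$ and the $\nu_i$, $i\in J$. A polynomial of degree less than $p$ on $\R^J\times\R$ is controlled by its restrictions to the $2^p$ hyperplanes $\{\nu_n=\nu'\cdot\sigma\}$, $\sigma\in\{-1,1\}^J$, with a constant depending only on $p$. So there are $\sigma$ and $\nu'\in\R^J$, $|\nu'|\le1$, with $|\Lambda(\nu',\nu'\cdot\sigma)|\gtrsim1$. For all $z$ in the face $Z_\sigma=\{z\in Z:z_J=\sigma\}$, the polynomial $\ell$ is then the same, and $|\ell|\gtrsim1$.

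Call $z\in Z_\sigma$ \emph{blind} if $|\mathcal I|<m\,n^{-C_1}$ for all probes at $z$. If $C_1$ is large, Lemma \ref{lem:tomography} excludes thirteen blind points with $|z_i\cdot z_j|\le n^{3/4}$. By Chebyshev's inequality, for each $z$ only a proportion $Cn^{-1/2}$ of the $z'\in Z_\sigma$ have $|z\cdot z'|>n^{3/4}$. Choosing points one after another, we see that fewer than half of the points of $Z_\sigma$ are blind. Therefore, if $z\in Z$ and a probe at $z$ are chosen uniformly at random, then $\sup_{\nu'}|\mathcal I|\ge m\,n^{-C_1}$ with probability at least $2^{-p-1}n^{-12}\ge n^{-13}$.

\emph{Step 3: all $\Lambda$.} The sphere $\{|\Lambda|=1\}$ has dimension at most $n^{p+12}$. For any fixed $C_2$ and large $n$, it has a net of mesh $m\,n^{-C_2}$ with at most $\exp(n^{p+13})$ points. Make $n^{p+27}$ independent choices of $(z,P)$. The probability that they all fail for some point of the net is at most $\exp(n^{p+13}-n^{p+14})$. The chosen points $z$ are distinct with probability close to one. We fix a successful outcome.

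If $C_2$ is large, every unit $\Lambda$ has $|\mathcal I|\ge\frac12m\,n^{-C_1}$ for some $\nu'$ and some chosen pair. For $N_2$ large, \eqref{I} gives \eqref{dual}. The last assertion follows from $\sum t_z\|P_z\|\lesssim m$.
\end{proof}

\section{Cancelling perturbations at a point}\label{sec:cancel}

We now complete the kernel. All sums over $z$ run over $Z_*$.

Let $(K,q)\in\mathcal D$. In $C^1(B_2)$,
\begin{equation}\label{atz}
(f+t_zP_z*w_b)(\hat z+r\eta)=r^2\big(1-\eta\cdot H_z\eta+\OO(r)\big),\qquad|H_z-I|\le1/n .
\end{equation}
So Lemma \ref{lem:well} applies in $B_{2r}(\hat z)$. Given channels $A_z$ from $\hat z$ to $x_*$ of radius $r$, and a source $\tilde f$ close to $f$, consider the following triangular system for the operator $L_K$:
\begin{itemize}
\item $w_b[\tilde f]$ is the solution in $B_{2r_1}(b)$ with source $\tilde f$;
\item $w_z[\tilde f]$ is the solution in $B_{2r}(\hat z)$ with source $\tilde f+t_zP_z*w_b[\tilde f]$;
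\item $F[\tilde f]=\tilde f+\sum_zA_z*w_z[\tilde f]$ in $B_{r_0}(x_*)$.
\end{itemize}
Here $t_z$ and $\hat z$ are always those of $f$. Write $w_z=w_z[f]$, and let $G_z$ be the Green operator of $\{w_z>0\}$. The linearization of $F$ at $f$ is
\[
F'\ell=\ell+\sum_zA_z*G_z(\ell+t_zP_z*G_b\ell).
\]

\begin{theorem}\label{thm:cancel}
Let $N_3$ be large, and let $q\mapsto\Pi_q\in\PP_{p-1}$ be any continuous map with $|\Pi_q|\le r^6$ for $|q|\le m^2$. There are $(K,q)\in\mathcal D$ and nonnegative channels $A_z$ as above such that
\begin{equation}\label{kernel}
K=K_0+\sum_z(t_zP_z+A_z),
\end{equation}
and the following hold.
\begin{itemize}
\item[(i)] $F[f]\le\Pi_q$ in $B_{r_0}(x_*)$, and $D^j(F[f]-\Pi_q)(x_*)=0$ for $0\le j<p$.
\item[(ii)] $D^j(F'\ell)(x_*)=0$ for all $\ell\in V$ and $1\le j<p$.
\end{itemize}
The profiles of the $A_z$ are bounded in $C^p$ by a power of $n$ that does not depend on $\Pi$.
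\end{theorem}

Before the proof we record a consequence of Lemma \ref{lem:well}(b) and \eqref{smoothing}, each applied twice. With exponents depending on $N_1,N_2,N_3$ but not on $\Pi$, if $\|E\|_{C^{13}(B_n)}\le n^{-C}$, then
\begin{equation}\label{expansion}
F[f+E]=F[f]+F'E+\OO\big(\|E\|^2_{C^{13}(B_n)}\big),\qquad F'E=\OO\big(\|E\|_{C^{13}(B_n)}\big)
\end{equation}
in $C^{13}(B_{r_0}(x_*))$. Also $F[f]=\OO(1)$ and $F'\ell=\OO(|\ell|)$ in $C^p(B_{r_0}(x_*))$, for $\ell\in V$.

In the rest of the section, hidden exponents do \emph{not} depend on $N_3$.

\subsection{Grazing channels}

Set
\[
\gamma=\tfrac16-s,\qquad\delta=r^{1-2\gamma},\qquad S=r^{3-\gamma}\delta^2 ,
\]
and use the variable $X$ given by $x=x_*+r\delta X$. Note that $\delta\le r^{2\gamma}=r/\delta$.

Fix $(K,q)\in\mathcal D$, and let $c_z,M_z$ be given by Lemma \ref{lem:ellipsoid} for $(K,H_z)$. Let $T_z=M_z^{-1/2}O_z$, where the rotation $O_z$ is chosen so that $T_ze_n$ points along $\hat z-x_*$. The required vector $O_ze_n$ stays close to a fixed one, so $O_z$ can be taken continuous in $(K,q)$. Define
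\[
\pi_zX=-(T_z^{-1}X)',\qquad h=\omega\cdot\pi_zX\quad\text{for }\omega\in\mathbb S^{n-2}.
\]
The null space of $\pi_z$ is $\R(\hat z-x_*)$. From now on $d\omega$ is the uniform probability measure on $\mathbb S^{n-2}$.

For $\theta\in C_c^\infty(\R)$, let
\begin{equation}\label{Psi}
\Psi[\theta](h)=\int\theta(\tau)\,(h-\tau)_+^{3/2+s}\,d\tau .
\end{equation}
Take $\theta_*,\theta_0,\dots,\theta_p$ from Lemma \ref{lem:profile}, and write $\Psi_*=\Psi[\theta_*]$, $\Psi_j=\Psi[\theta_j]$. Our unknown is a family $Y=(Y_{z,j})$ of polynomials of degree at most $p$ in $n-1$ variables. We let $A_z$ be the channel with matrix $T_z$ and profile $\kappa_z$, defined in the coordinates $\zeta=(1+\delta\tau)\omega$ by
\[
\frac{\kappa_z(\zeta)\,d\zeta}{|B_1|}=\frac{S}{c_zc_s\,r^{2+2s}(2\delta)^{3/2+s}}\Big(\theta_*(\tau)+\sum_{j=0}^pY_{z,j}(\omega)\,\theta_j(\tau)\Big)\,d\tau\,d\omega ,
\]
where $c_s=\int(1-t^2)_+^{1+s}dt$. For $|Y|\le1$, \eqref{mass} gives
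\begin{equation}\label{massA}
\|A_z\|\lesssim r^{-\gamma-2s}\delta^{1/2-s}\le r^\gamma .
\end{equation}
This is the place where $s<\frac16$ is needed.

\begin{lemma}\label{lem:graze}
Let $|Y|\le1$, and set $\Psi_{z,\omega}=\Psi_*+\sum_jY_{z,j}(\omega)\Psi_j$. Then
\begin{equation}\label{far}
S^{-1}|A_z*w_z(x)|\lesssim(1+|X|)^{3/2+s}\qquad\text{for }x\in B_{r_0}(x_*).
\end{equation}
Moreover, let $1\le X_0\lesssim1$ and $\ell\in V$ with $|\ell|\le1$. Then, as functions of $X$ in $C^p(B_{X_0})$,
\begin{align*}
S^{-1}A_z*w_z&=\int\Psi_{z,\omega}(h)\,d\omega+\OO(r^{\gamma/2}),\\
2r^2\delta\,S^{-1}A_z*G_z(\ell+t_zP_z*G_b\ell)&=\RR_z(\ell)\int\Psi_{z,\omega}'(h)\,d\omega+\OO(r^{\gamma/2}).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{atz} and Lemma \ref{lem:well}(a), at the point $\hat z+rT_z\eta$ we have
\[
w_z=c_zr^{2+2s}\big(1-|\eta|^2+\OO(r)\big)_+^{1+s},\qquad G_z1=(1+s)c_zr^{2s}\big(1-|\eta|^2+\OO(r)\big)_+^s .
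\]
On $B_{2r}(\hat z)$ we have $\ell+t_zP_z*G_b\ell=\RR_z(\ell)+\OO(r)$. By positivity, $G_z$ maps this function to $(\RR_z(\ell)+\OO(r))\,G_z1$.

We insert these expressions in the second line of \eqref{xray}, with $\xi=\delta T_z^{-1}X$. We use the identity $\int(a-\eta_n^2)_+^{1+s}d\eta_n=c_sa_+^{3/2+s}$ and its derivative in $a$. On the support of $\kappa_z$ we always have $1-|\xi'+t\zeta|^2\le C\delta(1+|X|)$, which gives \eqref{far}. If $|X|\le2X_0$, then $t=1+\OO(r)$, and
\[
1-|\xi'+t\zeta|^2+\OO(r)=2\delta\big(h-\tau+\OO(r/\delta+\delta)\big)=2\delta\big(h-\tau+\OO(r^{2\gamma})\big).
\]
Since $\frac12+s>\frac12$, both formulas follow in $C^0(B_{2X_0})$, with error $\OO(r^\gamma)$.

Next, differentiate the first line of \eqref{xray} in $X$. Each derivative of $\kappa_z$ comes with a factor $\delta$. So we obtain integrals of the same type, with profiles that have the same support and, up to a power of $n$, the same bound. Hence the left-hand sides are $\OO(1)$ in $C^{2p}(B_{2X_0})$, and so are the main terms on the right. Interpolation along segments gives the error $\OO(r^{\gamma/2})$ in $C^p(B_{X_0})$.
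\end{proof}

\subsection{Choice of the channels}

\begin{proof}[Proof of Theorem \ref{thm:cancel}]
We first construct channels and a new polynomial $\hat q$ for an arbitrary $(K,q)\in\mathcal D$, and then find a fixed point.

Write $\Psi_*=Q_*-\Theta$ as in Lemma \ref{lem:profile}, and define
\[
\hat q(x)=S\sum_z\int Q_*(h)\,d\omega,\qquad\Theta_*(X)=\sum_z\int\Theta(h)\,d\omega .
\]
Two of the lines $\R(\hat z-x_*)$ make an angle $\gtrsim1$, so $\max_z|\pi_zX|\gtrsim|X|$. Therefore
\begin{equation}\label{coercive}
S^{-1}\hat q\gtrsim|X|^2,\qquad\Theta_*\gtrsim\min\{|X|^2,|X|^p\},\qquad|\hat q|\lesssim S(r\delta)^{-2}=r^{1-\gamma}.
\end{equation}
In $B_{r_0}(x_*)$ we have $f_2\le0$ and $|\Pi_q(x)|\le S$. By \eqref{far} and \eqref{coercive}, there is $X_0\lesssim1$ such that, for all $|Y|\le1$,
\begin{equation}\label{sign}
f_2-\hat q-\Pi_q+\sum_zA_z*w_z\le0
\end{equation}
at the points of $B_{r_0}(x_*)$ with $|X|\ge X_0$.

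\emph{Step 1: a linear system.} Consider the following functions of $X$, which are affine in $Y$:
\begin{align*}
\mathcal E&=S^{-1}\Big(f_2-\hat q-\Pi_q+\sum_zA_z*w_z\Big)+\Theta_*,\\
\mathcal E_\ell&=2r^2\delta\,S^{-1}\big(F'\ell-\ell(x_*)\big)-\sum_z\RR_z(\ell)\int\Psi_*'(h)\,d\omega,\qquad\ell\in V .
\end{align*}
In $C^p(B_{X_0})$, the terms $S^{-1}f_2$ and $S^{-1}\Pi_q$ are $\OO(r)$, and $2r^2\delta S^{-1}(\ell-\ell(x_*))=\OO(r^\gamma|\ell|)$. By Lemma \ref{lem:graze}, for $|Y|\le1$ and $|\ell|\le1$,
\begin{equation}\label{system}
\begin{split}
\mathcal E&=\sum_{z,j}\int Y_{z,j}\Psi_j(h)\,d\omega+\OO(r^{\gamma/2}),\\
\mathcal E_\ell&=\sum_{z,j}\RR_z(\ell)\int Y_{z,j}\Psi_j'(h)\,d\omega+\OO(r^{\gamma/2})
\end{split}
\end{equation}
in $C^p(B_{X_0})$. We require that the Taylor polynomials of degree $p-1$ at $X=0$ of $\mathcal E$ and of all the $\mathcal E_\ell$ vanish.

Since $\Psi_j^{(i)}(0)=\delta_{ij}$, the unknown $Y_{z,j}$ contributes
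\[
\frac1{j!}\int Y_{z,j}\,h^j\,d\omega\quad(j<p)\qquad\text{and}\qquad\frac{\RR_z(\ell)}{(j-1)!}\int Y_{z,j}\,h^{j-1}\,d\omega\quad(j\ge1)
\]
to the Taylor polynomials of the two main terms. On homogeneous polynomials of degree $i$, the map $Q\mapsto\int Q(\omega)(\omega\cdot\xi)^id\omega$ is invertible, with inverse $\OO(1)$, because $\int Q^2d\omega\gtrsim|Q|^2$. It annihilates polynomials of the opposite parity.

We may thus use the parts of $Y_{z,j}$ of degrees $j$ and $j-1$ separately. In this way the point $z$ contributes $\tilde\psi_z$ to the first Taylor polynomial and $\RR_z(\ell)\psi_z$ to the second, where $\tilde\psi_z,\psi_z\in\PP_{p-1}$ are arbitrary and independent polynomials of $\pi_zX$. By Proposition \ref{prop:detect}, $\ell\mapsto\sum_z\RR_z(\ell)\psi_z$ is then an arbitrary linear map. Evaluating that proposition at a single $\ell$ shows that $\sum_z\tilde\psi_z$ is arbitrary too.

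So the main part of our system has a right inverse of norm $\OO(1)$. For $N_3$ large, the same is true for the linear part of the exact system, whose constant part is $\OO(r^{\gamma/2})$. Let $Y$ be its solution of least norm. Then $|Y|\lesssim r^{\gamma/2}$. Since $\theta_*\ge c>0$ on the supports of the $\theta_j$, the channels $A_z$ are nonnegative.

\emph{Step 2: consequences.} By \eqref{system} and Taylor's theorem, $|\mathcal E|\lesssim r^{\gamma/2}|X|^p$ in $B_{X_0}$. By \eqref{coercive}, $\mathcal E\le\Theta_*$ there. So \eqref{sign} holds in all of $B_{r_0}(x_*)$. Its left-hand side equals $S(\mathcal E-\Theta_*)$, and thus vanishes to order $p$ at $x_*$.

Near $h=0$, the function $\Psi_*'$ is a constant plus an odd function. Hence $\int\Psi_*'(h)\,d\omega$ is constant near $X=0$, and the equations for $\mathcal E_\ell$ give (ii).

\emph{Step 3: fixed point.} By Proposition \ref{prop:detect}, \eqref{massA}, and \eqref{coercive}, the map
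\[
(K,q)\longmapsto\Big(K_0+\sum_z(t_zP_z+A_z),\ \hat q\Big)
\]
sends $\mathcal D$ into itself if $N_3$ is large. Give $\mathcal D$ the topology of $C(\Sn)\times\PP_2$. By Lemmas \ref{lem:ellipsoid} and \ref{lem:well}(c), the quantities $t_z,\hat z,c_z,T_z$ and the coefficients of the linear system are continuous in $(K,q)$. The least norm solution of a surjective system is continuous in its coefficients. So the map is continuous, and its range is bounded in $C^1(\Sn)\times\PP_2$. Schauder's theorem provides a fixed point. At this point \eqref{kernel} holds and $f_2-\hat q=f$, so Step 2 gives (i).
\end{proof}

\section{Self-replicating solutions}\label{sec:replicate}

We now choose $\Pi$ and show that the resulting configuration reproduces itself. Hidden exponents may depend on $N_1,N_2,N_3$, but not on $N_4$.

Let $\phi_0(t)=c\int_0^t(1-\tau^2)^{27}d\tau$, normalized by $\phi_0(1)=1$, and let $\phi(t)=t-\phi_0(t)$. This odd polynomial of degree $55$ is strictly convex on $(0,1)$, and $\phi'\ge1$ on $[1,\infty)$. So its real zeros are $-1,0,1$, they are simple, and
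\begin{equation}\label{phi}
|\phi(t)|\ge c\dist(t,\{-1,0,1\}),\qquad|\phi(\pm1+t)-t|\le C|t|^{28}\quad\text{for }|t|\le1 .
\end{equation}
We apply $\phi$ to vectors componentwise. Set $\sigma=\eps^{1/550}$ and $\lambda=\sigma\eps$, and define
\[
\Pi_q(x_*+\sigma\xi)=\eps^{12}\Big(f\big(\phi(\xi)/\eps\big)+\eps^{1/2}\sum_{i=1}^n2^{-i}\phi_0(\xi_i)\Big),\qquad f=f_2-q .
\]
This polynomial has degree at most $550$, and $|\Pi_q|\lesssim\eps^2\sigma^{-550}=\eps$. For $N_4$ large, Theorem \ref{thm:cancel} applies. We fix the resulting $K$, $f$, and $\Pi=\Pi_q$. The kernel $K$ satisfies \eqref{K}.

The \emph{centres} are the points $x_y=x_*+\sigma y$, with $y\in\{-1,0,1\}^n$. By Theorem \ref{thm:cancel}(i), \eqref{expansion}, \eqref{negative}, and \eqref{phi}, there are $c_1>0$ and $R=n^C$ such that
\begin{equation}\label{R}
F[f+\eps^{12}](x)\le c_1\eps^{12}\Big(\frac{R^2}{16}-\min_y\frac{|x-x_y|^2}{\lambda^2}\Big)\qquad\text{in }B_{r_0}(x_*).
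\end{equation}
We take $R\ge n^{C_0+1}$. The exponent of $R$ does not depend on $N_4$.

\begin{definition}
A solution in $B_R$, for an admissible kernel $\tilde K$, is \emph{good} if its source has the form
\[
\tilde f=f+\ell+E,\qquad\ell\in V,\quad|\ell|\le\eps^{13},\quad\|E\|_{C^{13}(B_R)}\le\eps^{26}.
\]
\end{definition}

\begin{proposition}\label{prop:replicate}
There is a $C^{13}(\Sn)$-neighbourhood $\mathcal K$ of $K$ in the class \eqref{K} such that the following holds for each $\tilde K\in\mathcal K$. The solution in $B_R$ with source $f$ exists. Every good solution $w$ is supported in $B_n$, vanishes near $\partial B_{2r_1}(b)$, and satisfies $w\le1$ and $w(b)\ge r_1^3$.

Moreover, for at least $2^{n/2}$ of the points $y\in\{-1,1\}^n$, the function
\[
a_y^{-1}\,w(x_y'+\lambda_y\,\cdot\,)\,\mathbf 1_{B_R}
\]
is again a good solution, for some $x_y',\lambda_y,a_y$ with
\[
|x_y'-x_y|\le\lambda,\qquad\lambda/2\le\lambda_y\le2\lambda,\qquad\lambda_y^{13}\le a_y\le\lambda_y^{11}.
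\]
\end{proposition}

We first check that the triangular system of Section \ref{sec:cancel} contains all the interactions that matter. Let $D$ be the union of the disjoint balls
\[
B_{2r_1}(b),\qquad B_{2r}(\hat z)\quad(z\in Z_*),\qquad B_{\lambda R/2}(x_y)\quad(y\in\{-1,0,1\}^n).
\]
If $u$ is supported in $D$, we denote its pieces by $u^b,u^z,u^y$. For $z\in Z\setminus Z_*$, both $u^z$ and $t_zP_z$ are understood to be zero.

\begin{lemma}\label{lem:decouple}
Let $|u|\le1$ be supported in $D$. Up to errors whose derivatives of order at most $13$ are bounded by $e^{-n}$,
\begin{align*}
K*(u-u^b)&=0&&\text{in }B_{r_0}(b),\\
K*(u-u^z)&=t_zP_z*u^b&&\text{in }B_{r_0}(z),\ z\in Z,\\
K*(u-u^y)&=\textstyle\sum_zA_z*u^z&&\text{at the points of }B_{r_0}(x_*)\text{ for which }x_y\text{ is a nearest centre}.
\end{align*}
\end{lemma}

\begin{proof}
The line through two sites has direction $(\zeta,2)$ or $(\zeta,-1)$ with $\zeta\in\{-1,1\}^{n-1}$, or it is parallel or orthogonal to $e_n$. Each line of the first two types makes an angle at least $cn^{-1/2}$ with all the others. So, between the $r_0$-balls about two distinct sites, $P_z$ acts only for the pair $\{b,z\}$, and $A_z$ only for the pair $\{z,x_*\}$.

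Four kinds of errors remain. By \eqref{mass}, and up to powers of $n$, they are bounded as follows.
\begin{itemize}
\item The action of $K_0$ between distinct sites is at most $(Cr_0)^n$.
\item The action of $u^z$ near $b$, through $P_z$, is at most $(Cnr/r_1)^n$.
\item The action of all the $u^y$ near $z$, through $A_z$, is at most $(Cn\lambda R/r)^n$.
\item The pieces $u^{y'}$, $y'\ne y$, are at distance at least $\sigma/4$ from the points considered, so their total action is at most $(Cn\eps R/r)^n$.
\end{itemize}
Each base is less than $1/n$ by the choice of the exponents.
\end{proof}

\begin{lemma}\label{lem:barrier}
There is a Lipschitz function $0\le\bar w\le1$, compactly supported in $D$, such that $L_K\bar w\ge f+\frac12\eps^{12}$ in $\R^n$. Its pieces at $b$ and $z$ are $w_b[f+\eps^{12}]$ and $w_z[f+\eps^{12}]$.
\end{lemma}

\begin{proof}
Let $\bar f=f+\eps^{12}$. For $\bar w^y$ we take the rescaled function of Lemma \ref{lem:ellipsoid} with source $c_1\eps^{12}(R^2/16-|x-x_y|^2/\lambda^2)$. Then $\bar w\le Cr_1^2$. We check the inequality region by region, using Lemma \ref{lem:decouple} and $e^{-n}\le\frac12\eps^{12}$.

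In $B_{r_0}(b)$ we have $L\bar w^b\ge\bar f$. Inside $B_{2r_1}(b)$ this is the equation. Outside it follows from Lemma \ref{lem:well}(a), because the normalized source is concave and less than $-2$ there. In the same way, $L\bar w^z\ge\bar f+t_zP_z*\bar w^b$ in $B_{r_0}(z)$ for $z\in Z_*$. For $z\in Z\setminus Z_*$ we have $\bar f\le0$ in $B_{r_0}(z)$, by \eqref{negative}.

In $B_{r_0}(x_*)$, \eqref{R} gives $L\bar w^y\ge\bar f+\sum_zA_z*\bar w^z$ when $x_y$ is a nearest centre. At distance at least $r_0$ from the sites, $L\bar w\ge-Cr_0^{-2s}r_1^2\ge\bar f$, again by \eqref{negative}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:replicate}]
\emph{Step 1: the effective source.} If $\mathcal K$ is small, then $L_{\tilde K}\bar w\ge f+\frac14\eps^{12}\ge\tilde f$ in $B_R$, by \eqref{interp}. So the solution with source $f$ exists, and every good solution satisfies $w\le\bar w$. By (F3), good solutions are uniformly Lipschitz. Shrinking $\mathcal K$, we may assume that for all of them
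\[
\|(L_K-L_{\tilde K})w\|_\infty\le e^{-n},\qquad\|(K-\tilde K)*(w-w^y)\|_{C^{13}(B_{3\lambda R}(x_y))}\le e^{-n}.
\]

The piece $w^b$ is a solution for $L_K$ with source $\tilde f+K*(w-w^b)+(L_K-L_{\tilde K})w$. By Lemma \ref{lem:decouple} and (F3), it differs from $w_b[\tilde f]$ by $\OO(e^{-n})$ uniformly. Both are supported in $B_{(1+C/n)r_1}(b)$, so the same bound holds in $\|\cdot\|_{(r_1)}$. By \eqref{smoothing} and the same argument, $\|w^z-w_z[\tilde f]\|_{(r)}\lesssim e^{-n}$. Hence $w^y$ is a solution for $L_{\tilde K}$ in $B_{3\lambda R}(x_y)$, with a source equal to $F[\tilde f]+\OO(e^{-n})$ in $C^{13}$. By \eqref{expansion}, this source is
\[
F[f]+F'\ell+E',\qquad\|E'\|_{C^{13}(B_{3\lambda R}(x_y))}\lesssim\eps^{26}.
\]
By Theorem \ref{thm:cancel}, $F[f]+F'\ell=\Pi+F'\ell(x_*)+\OO(\sigma^{p-13})$ in $C^{13}$ on this ball. Here $\sigma^{p-13}\le\eps^{39}$.

Let $y\in\{-1,1\}^n$. By \eqref{phi}, the function $w^\sharp(\xi)=\eps^{-12}\lambda^{-2s}w^y(x_y+\lambda\xi)$ is a solution with source
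\[
f^\sharp=f+\Big(\eps^{1/2}\sum_{i=1}^n2^{-i}y_i+\eps^{-12}F'\ell(x_*)\Big)+\eps^{-12}E'(x_y+\lambda\,\cdot\,)+\OO(\eps^{27})\qquad\text{in }C^{13}(B_{3R}).
\]

\emph{Step 2: choice of $y$.} We have $\eps^{-12}F'\ell(x_*)=\OO(\eps)$, so this number lies in $(-\eps^{1/2},\eps^{1/2})$. Let $j_0=\lceil14\log_2(1/\eps)\rceil\le C\log n$. We can choose $y_1,\dots,y_{j_0}$ so that the constant in parentheses is at most $\eps^{14}$ in absolute value, whatever the remaining signs. This leaves $2^{n-j_0}\ge2^{n/2}$ choices of $y$.

The term with $E'$ is the sum of its Taylor polynomial of degree $12$, which is $\OO(\eps^{14})$, and of a remainder that is $\OO(\eps^{14}\lambda^{13})$ in $C^{13}(B_{3R})$. Since $\lambda\le\eps$, for the chosen $y$ we get
\[
f^\sharp=f+\ell_1+\OO(\eps^{27}),\qquad\ell_1\in\PP_{12},\quad|\ell_1|\lesssim\eps^{14}.
\]

\emph{Step 3: removing the symmetries.} By \eqref{split}, $\ell_1=\ell'+\alpha f+v\cdot\nabla f+\alpha'(\xi-b)\cdot\nabla f$, with $\ell'\in V$ and all coefficients $\OO(\eps^{14})$. Let $\Xi(\xi)=\xi-v-\alpha'(\xi-b)$. The function $(1-\alpha)(1-\alpha')^{-2s}\,w^\sharp\circ\Xi$ is a solution in $B_R$, with source
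\[
(1-\alpha)\,f^\sharp\circ\Xi=f+\ell'+\OO(\eps^{27})\qquad\text{in }C^{13}(B_R).
\]
For $N_4$ large, the spare factor $\eps$ absorbs the powers of $n$, and this solution is good.

Finally, $\lambda_y=(1-\alpha')\lambda$, and $a_y$ is within a factor $2$ of $\eps^{12}\lambda^{2s}=\lambda^{\vartheta}$, where $\vartheta=12\cdot\frac{550}{551}+2s\in(11.9,12.4)$. The bound $w(b)\ge r_1^3$ follows from Step 1 and Lemma \ref{lem:well}(a). The remaining assertions follow from $w\le\bar w$.
\end{proof}

\section{Persistence of degenerate points in obstacle problems}\label{sec:final}

It remains to realize a good solution inside problem \eqref{obstacle}, and to iterate. We recall that, for a bounded Lipschitz obstacle with $\{\varphi>0\}$ bounded, \eqref{obstacle} has a unique solution. By the comparison principle, $\|\nabla u\|_\infty\le\|\nabla\varphi\|_\infty$ and the map $\varphi\mapsto u$ is $1$-Lipschitz in $L^\infty$; see \cite{CRS,book}.

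\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal K$ be given by Proposition \ref{prop:replicate}, and let $L$ be the operator of a kernel $\tilde K\in\mathcal K$.

\emph{Step 1: the obstacle.} Let $W$ be the solution in $B_R$ with source $f$. It is supported in $B_n$ and bounded by $1$. By \eqref{negative}, $LW\ge f+1$ outside $B_{R/2}$.

Let $\chi_1\in C_c^\infty(B_{4R})$ satisfy $0\le\chi_1\le1$ and $\chi_1=1$ in $B_{3R}$. The function $\bar f=\chi_1f+(1-\chi_1)LW$ is smooth, and it is integrable together with all its derivatives. The symbol of $L$ is comparable to $|\xi|^{2s}$. So the Fourier transform gives a smooth $\varphi_1$, tending to zero at infinity with all its derivatives, such that $L\varphi_1=-\bar f$.

Let $u_0=\varphi_1+W$. Then $Lu_0=\chi_1(LW-f)\ge0$, and $u_0\ge0$ by the maximum principle. Let $\varphi_0=\chi_2\varphi_1$, where $\chi_2\in C_c^\infty(\R^n)$, $0\le\chi_2\le1$, and $\chi_2=1$ in $B_{4R}$. Outside $B_{4R}$ we have $Lu_0=0$ and $\varphi_0\le\varphi_1=u_0$. Therefore $u_0$ solves \eqref{obstacle} with obstacle $\varphi_0$.

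\emph{Step 2: nearby obstacles.} Let $\|\varphi-\varphi_0\|_{C^{14}(\R^n)}<\eps_0$, and let $u$ be the solution. Then $\|u-u_0\|_\infty\le\eps_0$. If $\eps_0$ is small, \eqref{interp} gives $Lu\ge\frac12$ in $B_{3R}\setminus B_{R/2}$, and so $u=\varphi$ there. Thus $(u-\varphi)\mathbf 1_{B_R}$ is a solution in $B_R$ with source
\[
-L\varphi+\tilde K*\big((u-\varphi)\mathbf 1_{\R^n\setminus B_{3R}}\big).
\]
For $\varphi=\varphi_0$ this source equals $f$. In general it tends to $f$ in $C^{13}(B_R)$ as $\eps_0\to0$. So the solution is good if $\eps_0$ is small.

\emph{Step 3: iteration.} We apply Proposition \ref{prop:replicate} repeatedly, keeping exactly $\lceil2^{n/2}\rceil$ copies each time. We obtain a tree of nested balls, on each of which $u-\varphi$ is a rescaled good solution. In the coordinates in which a ball is $B_R$, its children lie in $B_2$ and are at distance at least $\sigma$ from one another. The points that belong to a ball of every generation form a Cantor set $\Sigma$.

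Distinct balls of generation $j$ are at distance at least $(\lambda/2)^j$, and the uniform measure on the tree gives each of them mass at most $2^{-nj/2}$. By the mass distribution principle,
\[
\dim_{\mathcal H}\Sigma\ge\frac{n\log2}{2\log(2/\lambda)}\ge\frac{c\,n}{\log n}.
\]

Let $x_0\in\Sigma$. Denote by $\lambda^{(j)}$ and $a^{(j)}$ the products of the first $j$ factors $\lambda_y$ and $a_y$ along its branch. The ball of radius $\lambda^{(j)}R/2$ about $x_0$ lies in the ball of generation $j$, and it contains the corresponding copy of $B_{2r_1}(b)$. So the supremum of $u-\varphi$ on it lies between $r_1^3a^{(j)}$ and $a^{(j)}$. Since $(\lambda^{(j)})^{13}\le a^{(j)}\le(\lambda^{(j)})^{11}$ and consecutive radii are comparable, \eqref{order} follows. In particular, $x_0$ is a degenerate free boundary point.

These copies of $B_{2r_1}(b)$ are pairwise disjoint and converge to $x_0$. In each of them, $u-\varphi$ is positive at the centre and vanishes near the boundary. So each contains a component of $\{u>\varphi\}$, and a nonempty part of the free boundary that is both relatively open and closed. This gives the last assertions.
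\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
Even polynomials are dense among the even functions of $C^{13}(\Sn)$, so $\mathcal K$ contains a kernel of the required form. Take $\varphi=e^{\tau\Delta}\varphi_0-\eps_0/2$ with $\tau>0$ small, and $t_0=\eps_0/4$.
\end{proof}

\appendix

\section{Auxiliary lemmas}

\begin{lemma}\label{lem:poly}
Fix $k$. On $\PP_k$, the quantities
\[
|Q|,\qquad\sup_{B_1}|Q|,\qquad\Big(\frac1{|B_1|}\int_{B_1}Q^2\,(1-|x|^2)\,dx\Big)^{1/2}
\]
are equivalent up to factors $n^{C(k)}$. For homogeneous $Q$, they are also equivalent to the quadratic mean of $Q$ on $\Sn$.
\end{lemma}

\begin{proof}
We have $\dim\PP_k\le(n+1)^k$, and each monomial involves at most $k$ variables. This gives the equivalence of the first two quantities. On a sphere centred at the origin, the reproducing kernel of $\PP_k$ is constant on the diagonal, by rotation invariance. So $\sup Q^2$ there is at most $\dim\PP_k$ times the mean of $Q^2$. Finally, on each ray, $Q$ is controlled on $[0,1]$ by its $L^2$ norm on $[1-2/n,1-1/n]$, up to a power of $n$.
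\end{proof}

\begin{lemma}\label{lem:profile}
With the notation \eqref{Psi}, there are $\theta_*\in C_c^\infty(\R)$ and $\theta_0,\dots,\theta_p\in C_c^\infty((-2,-1))$, depending only on $s$, with the following properties.
\begin{itemize}
\item[(a)] $\theta_*\ge0$, and $\theta_*>0$ on $[-2,-1]$.
\item[(b)] $\Psi[\theta_*]=Q_*-\Theta$, where $Q_*$ is a quadratic polynomial with $Q_*(0)\ge0$ and $Q_*''=1$. The function $\Theta$ is a positive multiple of $h^p$ near $0$, and $\Theta\ge c\min\{h^2,h^p\}$ in $\R$.
\item[(c)] $\Psi[\theta_j]^{(i)}(0)=\delta_{ij}$ for $0\le i,j\le p$.
\end{itemize}
\end{lemma}

\begin{proof}
The derivatives of orders $0,\dots,p$ of $t^{3/2+s}$ are linearly independent on $(1,2)$, which gives (c).

The operator $\mathcal A\theta=\Psi[\theta]''$ is a positive multiple of convolution with $h_+^{s-1/2}$. On smooth functions vanishing near $-\infty$, its inverse is given by Abel's formula $\mathcal A^{-1}\psi=c\,\psi'*h_+^{-s-1/2}$.

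Let $\psi_0$ be smooth and nondecreasing, equal to $0$ for $h\le-4$ and to $1$ for $h\ge-3$. Then $\mathcal A^{-1}\psi_0\ge0$, with strict inequality for $h\ge-3$. Let $0\le\psi_1\in C_c^\infty((-1,1))$ be equal to $h^{p-2}$ near $0$. Then $\mathcal A^{-1}\psi_1$ vanishes for $h\le-1$, and an integration by parts shows that it is negative for $h\ge2$. So $\mathcal A^{-1}(\psi_0-a\psi_1)\ge0$ for small $a>0$.

Let $\theta_*$ be this function multiplied by a cutoff that equals $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. Then (a) holds. Moreover $\mathcal A\theta_*\le\psi_0-a\psi_1\le1$, the first inequality is an equality for $h\le2$, and $\mathcal A\theta_*\to0$ at $\pm\infty$. Let $Q_*$ be the Taylor polynomial of degree two of $\Psi[\theta_*]$ at $0$. Then $\Theta''=1-\mathcal A\theta_*$ is nonnegative, equals $ah^{p-2}$ near $0$, and tends to $1$ at $\pm\infty$. This gives (b).
\end{proof}

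\begin{thebibliography}{99}

\bibitem{AJS} N. Abatangelo, S. Jarohs, A. Salda\~na, \emph{Fractional Laplacians on ellipsoids}, Math. Eng. 3 (2021).

\bibitem{AR} N. Abatangelo, X. Ros-Oton, \emph{Obstacle problems for integro-differential operators: higher regularity of free boundaries}, Adv. Math. 360 (2020); arXiv:1909.10339.

\bibitem{BD} C. Bonatti, L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem{CRS} L. Caffarelli, X. Ros-Oton, J. Serra, \emph{Obstacle problems for integro-differential operators: regularity of solutions and free boundaries}, Invent. Math. 208 (2017).

\bibitem{CSS} L. Caffarelli, S. Salsa, L. Silvestre, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008).

\bibitem{CC} M. Carducci, R. Colombo, \emph{Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian}, arXiv:2412.16066.

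\bibitem{Dyda} B. Dyda, \emph{Fractional calculus for power functions and eigenvalues of the fractional Laplacian}, Fract. Calc. Appl. Anal. 15 (2012).

\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, \emph{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem{book} X. Fern\'andez-Real, X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Progress in Mathematics 350, Birkh\"auser, 2024.

\bibitem{FT} X. Fern\'andez-Real, C. Torres-Latorre, \emph{Generic regularity of free boundaries for the thin obstacle problem}, Adv. Math. 433 (2023).

\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020).

\bibitem{Hu} Y. Hu, \emph{Generic regularity for the classical obstacle problem in dimension six}, arXiv:2612.20733.

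\bibitem{Kim} S. Kim, \emph{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.

\bibitem{Kit} S. Kitano, \emph{Ellipsoidal positivity sets for fractional obstacle problems with quadratic forcing}, arXiv:2609.00703.

\bibitem{Mon} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003).

\bibitem{Sch} D. G. Schaeffer, \emph{An example of generic regularity for a non-linear elliptic equation}, Arch. Ration. Mech. Anal. 57 (1974).

\bibitem{Sil} L. Silvestre, \emph{Regularity of the obstacle problem for a fractional power of the Laplace operator}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{Whi} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935).

\end{thebibliography}

\end{document}
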